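\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\eqdef}{\triangleq}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cons}{\mathcal{C}}
\newcommand{\prods}{\mathcal{P}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\PLS}{\mathsf{PLS}}
\newcommand{\PPAD}{\mathsf{PPAD}}
\newcommand{\CLS}{\mathsf{CLS}}
\DeclareMathOperator{\spn}{span}

\title{Hydraulics for Indivisible Customers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\fbox{\parbox{0.9\textwidth}{``If your laptop cannot find it, neither can the market.''\hfill{\footnotesize attributed to Kamal Jain}}}
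\end{center}

\begin{abstract}
Can a market of large, indivisible customers find its equilibrium? Each customer subscribes to one of the service providers acceptable to her, adds her weight to its load, and pays a cost that grows with this load. For infinitesimal customers, an equilibrium can be found by pouring liquid into communicating vessels. For indivisible customers, the game is a weighted singleton congestion game. A pure Nash equilibrium still exists, but the complexity of finding one has been open for two decades, even when cost is load divided by bandwidth.

We show that this problem has a hidden monotone structure. For arbitrary acceptable sets, provider-dependent weights and nondecreasing costs, we give a pseudo-polynomial algorithm for an exact pure equilibrium, a fully polynomial approximation scheme, and an exact polynomial algorithm for every fixed number of providers. We also show that the unrestricted problem reduces to finding Tarski fixed points. It therefore lies in $\CLS$ and, in contrast to the same problem for general congestion games, is not $\PLS$-complete unless $\PLS\subseteq\PPAD$. For linear costs, which include load balancing on unrelated machines, it reduces further to mean-payoff games. All results but the last extend to weighted matroid congestion games. Our algorithms may start from any allocation, and do not increase its highest cost.
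\end{abstract}

\section{Introduction}

\subsection{Setting}

\subsubsection{Large Customers}

Gonczarowski and Tennenholtz~\cite{GT14} show that competition among internet service providers (ISPs) can produce a market split that looks collusive. In their model, ISPs first choose a quality of service, and each customer then picks the least congested ISP among those good enough for her. The analysis rests on the customers reaching an equilibrium, whatever the ISPs offer. For a continuum of customers, they support this premise with an efficient construction: ISPs are vessels, customers are liquid, and the equilibrium loads are the levels at which the liquid comes to rest.

Many customers are not infinitesimal. A university or a streaming company congests its ISP noticeably, and takes this into account when choosing. We therefore consider finitely many customers, each with an arbitrary set of acceptable ISPs and with a \emph{weight}, which may depend on the ISP. Each ISP has a nondecreasing \emph{cost function} of its load, for instance load divided by bandwidth. An assignment of customers to ISPs is a \emph{Nash equilibrium} if no customer would pay less after moving to another acceptable ISP.

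An equilibrium exists, because each improving move lexicographically decreases the sorted list of the customers' costs. This argument says little about finding one. Best-response dynamics can take superpolynomially many steps, even for polynomially bounded weights~\cite{ARV09}. The hydraulic picture also seems to fail: a small customer may drive away a large one, so that pouring more into a vessel lowers its level.

\subsubsection{Finding an Equilibrium}

We recover the hydraulic picture by changing the meaning of a level. For us, the level of an ISP is a \emph{guarantee} that its final load will be at least this high. Actual loads go up and down, but the guarantees only rise. This gives our first main result.

\begin{theorem}[Informal version of Theorem~\ref{time} and Corollaries~\ref{exact} and~\ref{fptas}]\label{intro-alg}
For arbitrary acceptable sets, weights and nondecreasing costs:
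\begin{enumerate}
\item A Nash equilibrium can be computed in time polynomial in the input size and in the number of distinct values of a cost function. In particular, it can be computed in pseudo-polynomial time.
\item A $(1+\varepsilon)$-approximate equilibrium can be computed in time polynomial in the input size and in $1/\varepsilon$.
\item For every fixed number of ISPs, a Nash equilibrium can be computed in polynomial time.
\end{enumerate}
In each case, the highest cost can be kept at or below that of any given assignment.
\end{theorem}

\subsubsection{Prima Facie Hardness}

Finding a pure equilibrium of a congestion game is a standard example of a $\PLS$-complete problem, that is, one as hard as any local search~\cite{FPT04}. With weights and linear costs, it is $\PLS$-complete already on series-parallel networks~\cite{FKL20}. Our game has exponentially large weights, arbitrary costs and slow dynamics, so one might expect it to be $\PLS$-complete as well. Our second main result rules this out, barring a collapse of complexity classes.

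\begin{theorem}[Informal version of Theorems~\ref{cls} and~\ref{mpg}]\label{intro-class}
With all numbers given in binary, and with any number of ISPs:
\begin{enumerate}
\item Finding a Nash equilibrium is in $\CLS=\PPAD\cap\PLS$. Hence neither this problem nor any special case of it is $\PLS$-complete, unless $\PLS\subseteq\PPAD$.
\item For linear costs, the problem reduces in polynomial time to solving mean-payoff games.
\end{enumerate}
\end{theorem}

We do not obtain an exact polynomial algorithm in full generality; see Section~\ref{discussion}.

\subsection{Alternative Interpretations/Applications}

If customers are jobs and ISPs are machines, our model is selfish load balancing~\cite{KP99}. It includes related machines with assignment restrictions, as well as unrelated machines. For the latter, we find in polynomial time a $(1+\varepsilon)$-approximate equilibrium whose makespan is at most twice the optimum. If customers are flows and ISPs are parallel links, the model is unsplittable selfish routing. In Section~\ref{multiple}, we let each customer buy a basis of a matroid, such as a spanning tree of a network.

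Following~\cite{GT14}, we speak from now on of \emph{consumers} and \emph{producers}.

\subsection{Related Work}

The hydraulic construction of~\cite{GT14} was extended to arbitrary acceptable sets, still with a continuum of consumers, in~\cite{GT16}. Two-stage location games with indivisible clients, on identical facilities, are studied by Krogmann et al.~\cite{KLSUV24}.

For indivisible consumers, polynomial algorithms are known when one source of heterogeneity is removed. Fotakis et al.~\cite{FKKMS02} and Feldmann et al.~\cite{FGLMR03} treat different weights and bandwidths when every producer is acceptable to everyone. Gairing, L\"ucking, Mavronicolas and Monien~\cite{GLMM04} treat different weights and acceptable sets when the producers are identical. Ieong et al.~\cite{IMNSS05} and Ackermann, R\"oglin and V\"ocking~\cite{ARV08} treat unweighted singleton and matroid games. Even-Dar, Kesselman and Mansour~\cite{EKM07} bound the length of improvement dynamics; their bounds for unrelated machines are exponential. For general weighted games with linear costs, constant-factor approximate equilibria can be computed efficiently~\cite{CFGS15}. For general congestion games with arbitrary costs, even approximation is $\PLS$-complete~\cite{SV08}.

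Ackermann, R\"oglin and V\"ocking~\cite{ARV09} prove that weighted matroid games have pure equilibria, and that best-response dynamics in them need not converge in pseudo-polynomial time. The complexity of weighted variants of such games is raised again by Harks~\cite{Harks26}. To our knowledge, no pseudo-polynomial algorithm, fully polynomial approximation scheme or containment in $\PPAD$ was known for pure equilibria, even on unrelated machines.

Our proof borrows several ideas. Working downward from the highest cost is common to~\cite{GT14,GT16,GLMM04}. Rising levels resemble the salary adjustments of Kelso and Crawford~\cite{KC82} and the admission cutoffs of Azevedo and Leshno~\cite{AL16}. The use of Tarski's theorem for such processes follows Adachi~\cite{Adachi00}, and deferred acceptance with indivisible sizes appears in~\cite{DGI06}. Letting an agent fall back on her current place is familiar from house allocation with existing tenants~\cite{AS99}. What is new is that an admission cutoff can serve as a permanent lower bound on the load, and that these bounds survive while the highest cost is lowered.

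\section{Notation}

\begin{definition}[Notation]\leavevmode
\begin{itemize}
\item We write $\N\eqdef\{0,1,2,\ldots\}$, and $\ind{\cdot}$ for the indicator of a condition.
\item The consumers are $\cons\eqdef\{0,\ldots,n-1\}$ and the producers are $\prods\eqdef\{0,\ldots,m-1\}$.
\item Vectors are compared coordinatewise. A map $T$ is \emph{monotone} if $x\le y$ implies $T(x)\le T(y)$.
\item $(\tau_{-j},t)$ is the vector $\tau$ with coordinate $j$ replaced by $t$.
\item For a set $X$, we abbreviate $X\cup\{j\}$ to $X+j$, and $X\setminus\{j\}$ to $X-j$.
\end{itemize}
\end{definition}

\section{Prelude: The Consumer Game}\label{game}

\begin{definition}[Consumer Game]
A \emph{consumer game} consists of a nonempty \emph{acceptable set} $S_i\subseteq\prods$ for each consumer $i$, a positive integer \emph{weight} $w_{ij}$ for each $j\in S_i$, and a nondecreasing \emph{cost function} $f_j:\N\to\N$ for each producer $j$. We let $W\eqdef\max_j\sum_{i:j\in S_i}w_{ij}$ be the largest possible load.
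\end{definition}

Weights are given in binary. Cost functions are given in any fixed format that guarantees monotonicity and allows evaluation in polynomial time, such as step functions or polynomials with nonnegative coefficients. Rational costs, such as load divided by bandwidth, are handled by clearing denominators.

\begin{definition}[Profile; Nash Equilibrium]\leavevmode
\begin{enumerate}
\item A \emph{profile} is a vector $s$ with $s_i\in S_i$ for every $i$. The \emph{load} on $j$ is $\ell^s_j\eqdef\sum_{i:s_i=j}w_{ij}$.
\item The \emph{cost} of consumer $i$ is $c_i(s)\eqdef f_{s_i}(\ell^s_{s_i})$. The \emph{peak cost} of $s$ is $K(s)\eqdef\max_ic_i(s)$.
\item $s$ is a \emph{$(1+\varepsilon)$-equilibrium} if $c_i(s)\le(1+\varepsilon)f_j(\ell^s_j+w_{ij})$ for all $i$ and all $j\in S_i-s_i$. It is a \emph{Nash equilibrium} if this holds with $\varepsilon=0$.
\end{enumerate}
\end{definition}

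With a continuum of consumers and increasing costs, equilibrium loads are unique and grow with the population. Both properties fail here.

\begin{example}[Loads are Not Unique]
Four consumers of weights $1,1,2,2$ choose between two producers with $f_j(x)=x$. The split $\{1,2\},\{1,2\}$ and the split $\{2,2\},\{1,1\}$ are both Nash equilibria.
\end{example}

\begin{example}[Pouring may Lower the Load]\label{nonmonotone}
Let $f_0(x)=6x$ and $f_1(x)=7x$. Consumer $0$ has weight $3$ and accepts both producers. When alone, she chooses producer $0$. Now add consumer $1$, who has weight $1$ and accepts only producer $0$. In the unique equilibrium consumer $0$ chooses producer $1$, so the load on producer $0$ falls from $3$ to $1$.
\end{example}

\section{Rising Levels and a Falling Ceiling}\label{main}

In Section~\ref{static}, we let consumers shop under a common budget. In Section~\ref{dynamic}, we vary this budget to obtain an equilibrium. Section~\ref{complexity} draws the computational conclusions. Proofs are given in Appendix~\ref{main-proofs}.

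\subsection{Static Analysis: A Fixed Budget}\label{static}

\begin{definition}[Levels; Quotes]
Let $\Lambda\eqdef\{0,\frac1n,\frac2n,\ldots,W\}$. Given \emph{levels} $\tau\in\Lambda^\prods$, the \emph{quote} of producer $j\in S_i$ to consumer $i$ is
\[
q_{ij}(\tau)\eqdef f_j\Bigl(\bigl\lfloor\tau_j+\tfrac in\bigr\rfloor+w_{ij}\Bigr).
\]
Her \emph{best quote} is $q_i(\tau)\eqdef\min_{j\in S_i}q_{ij}(\tau)$. Her \emph{favourite} $d_i(\tau)$ is the lowest-numbered producer that attains this minimum.
\end{definition}

Thus $q_{ij}(\tau)$ is what $i$ would pay on joining $j$ if the load on $j$ were $\tau_j$, rounded down or up. The rounding is staggered so that raising a level by $\frac1n$ affects only one consumer.

For the rest of this subsection, fix a profile $s$, a set $Z\subseteq\cons$ of \emph{settled} consumers, and a \emph{budget} $\beta\in\N$. Settled consumers stay where $s$ puts them. Every other consumer applies to her favourite, provided that its quote is within the budget.

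\begin{definition}[Demand; Overflow; Backing]\label{demand}
The \emph{demand} for producer $j$ and its \emph{volume} are
\[
D_j(\tau)\eqdef\{i\notin Z\mid d_i(\tau)=j,\ q_i(\tau)\le\beta\},\qquad
v_j(\tau)\eqdef\sum_{i\in Z:\,s_i=j}w_{ij}+\sum_{i\in D_j(\tau)}w_{ij}.
\]
Producer $j$ \emph{overflows} at $\tau$ if $D_j(\tau)\ne\emptyset$ and $f_j(v_j(\tau))>\beta$. The vector $\tau$ is \emph{backed} if $v_j(\tau)\ge\tau_j$ for every $j$.
\end{definition}

\begin{definition}[Level Map]
Given a \emph{base} $\sigma\in\Lambda^\prods$, the \emph{level map} $T:\Lambda^\prods\to\Lambda^\prods$ is
\[
T_j(\tau)\eqdef\min\bigl\{t\in\Lambda\mid t\ge\sigma_j\text{ and $j$ does not overflow at }(\tau_{-j},t)\bigr\}.
\]
\end{definition}

\begin{theorem}[Fixed Points are Backed]\label{fixed}
The level map is well defined, monotone, and computable in polynomial time. If the base $\sigma$ is backed, then every fixed point $\tau$ of $T$ satisfies $\tau\ge\sigma$, is backed, and has no overflowing producer.
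\end{theorem}

To see why backing is preserved, consider the last consumer whom a rising level drives away. Just before she leaves, the level plus her weight is affordable, while the volume of the others plus her weight is not. Her weight appears on both sides. However large it is, the volume she leaves behind therefore exceeds the level.

\subsection{Dynamics: Lowering the Ceiling}\label{dynamic}

Algorithm~\ref{alg} maintains a profile $s$ and a \emph{ceiling} $\lambda$ on the costs of the unsettled consumers. In each round it tries a budget below the ceiling. If all unsettled consumers can still afford their favourites at the resulting fixed point, they move there and the ceiling falls. Otherwise the profile stays as it was. \textbf{The raised levels are kept in both cases.} Once all of a consumer's quotes reach the ceiling, she is settled at her current producer, even if it is not her favourite.

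\begin{algorithm}[ht]
\caption{From an arbitrary profile $s$ to a Nash equilibrium}\label{alg}
\begin{algorithmic}[1]
\State $Z\gets\emptyset$;\quad $\tau\gets(0,\ldots,0)$;\quad $\lambda\gets K(s)$
\Loop
\State $Z\gets Z\cup\{i\mid q_i(\tau)\ge\lambda\}$\label{settle}
\State \textbf{if} $Z=\cons$ \textbf{then return} $s$
\State $\alpha\gets\max_{i\notin Z}q_i(\tau)$;\quad $\beta\gets\lfloor(\alpha+\lambda)/2\rfloor$\Comment{$\alpha\le\beta<\lambda$}
\State $\tau\gets$ any fixed point of the level map for $(s,Z,\beta)$ with base $\tau$\label{call}
\If{$q_i(\tau)\le\beta$ for all $i\notin Z$}\Comment{the round \emph{succeeds}}
\State $s_i\gets d_i(\tau)$ for all $i\notin Z$;\quad $\lambda\gets\beta$
\EndIf
\EndLoop
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Equilibrium from Few Fixed Points]\label{reduction}
Start Algorithm~\ref{alg} from a profile with peak cost $K$. Whichever fixed points are chosen, it executes line~\ref{call} at most $n\lceil\log_2(K+1)\rceil$ times, and returns a Nash equilibrium with peak cost at most $K$.
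\end{theorem}

\begin{example}[Example~\ref{nonmonotone}, Continued]
Start with both consumers at producer $0$. Then $\lambda=24$, $\alpha=18$ and $\beta=21$. Producer $0$ overflows at levels $0$ and $\frac12$. At level $1$, consumer $0$ turns to producer $1$. The round succeeds, and she is settled there. The load on producer $0$ has fallen from $4$ to $1$, while its level has risen from $0$ to $1$ and is still backed.
\end{example}

\subsection{Complexity}\label{complexity}

Let $V$ be the largest number of distinct values that a single function $f_j$ takes on $\{0,\ldots,2W\}$. Quotes never fall, so each changes fewer than $V$ times during the entire run.

\begin{theorem}[Running Time]\label{time}
Given a profile $s$, a Nash equilibrium with peak cost at most $K(s)$ can be computed in time polynomial in the input size and in $V$.
\end{theorem}

\begin{corollary}[Exact Equilibria]\label{exact}
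Such an equilibrium can be computed in polynomial time under any one of the following conditions.
\begin{enumerate}
\item The weights are polynomially bounded.
\item The cost functions are given as tables or as step functions.
\item At each producer, either the number of distinct weights is bounded by a constant, or only logarithmically many consumers accept it.
\item The number of producers is bounded by a constant.
\end{enumerate}
\end{corollary}

\begin{corollary}[Fully Polynomial Approximation Scheme]\label{fptas}
Given a profile $s$ and a rational $\varepsilon\in(0,1]$, a $(1+\varepsilon)$-equilibrium with peak cost at most $K(s)$ can be computed in time polynomial in the input size and in $1/\varepsilon$. In particular, if $f_j(x)=x$ for all $j$, then within this time one can compute a $(1+\varepsilon)$-equilibrium with peak cost at most $2\min_{s'}K(s')$.
\end{corollary}

Corollary~\ref{fptas} places no restriction on how steeply costs may grow. Finally, since Theorem~\ref{reduction} allows any fixed point, the fixed points need not be found by raising levels step by step.

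\begin{theorem}[Membership in $\CLS$]\label{cls}
Finding a Nash equilibrium of a consumer game is in $\PPAD\cap\PLS=\CLS$.
\end{theorem}

\section{Heterogeneous Bandwidths and Mean-Payoff Games}\label{linear}

A consumer game is \emph{linear} if $f_j(x)=a_jx+b_j$ for integers $a_j\ge1$ and $b_j\ge0$. This covers ISPs with different bandwidths, as well as unrelated machines.

In a \emph{mean-payoff game}~\cite{ZP96}, two players move a token forever along the edges of a directed graph with integer edge weights, the owner of the current vertex choosing the edge. The problem is to decide whether the first player can guarantee a nonnegative long-run average weight.

\begin{theorem}[Linear Games Reduce to Mean-Payoff Games]\label{mpg}
Given a linear consumer game and a profile $s$, a Nash equilibrium with peak cost at most $K(s)$ can be computed in polynomial time with an oracle for mean-payoff games.
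\end{theorem}

Thus any polynomial or quasi-polynomial algorithm for mean-payoff games gives one of the same kind for load balancing. The proof, in Appendix~\ref{linear-proofs}, writes the level map using only minima, maxima and additions of constants. The main step is to express in this way whether a set of consumers is heavy enough to cause an overflow.

\section{Multiple Products}\label{multiple}

A consumer may need several products: two ISPs for redundancy, one supplier of each of several goods, or enough links to connect her offices. In each case, the acceptable bundles are the bases of a matroid.

\begin{definition}[Matroid Consumer Game]
In a \emph{matroid consumer game}, each consumer $i$ has a matroid on $S_i$, with independence testable in polynomial time, and chooses a basis $s_i$. The load on $j$ is $\ell^s_j\eqdef\sum_{i:j\in s_i}w_{ij}$, and $i$ pays $\sum_{j\in s_i}f_j(\ell^s_j)$. Equilibria are defined with respect to deviations to arbitrary bases. The peak cost is the largest value of $f_j(\ell^s_j)$ over the producers in use.
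\end{definition}

This is a natural boundary. In the sense made precise in~\cite{ARV09}, matroids are the maximal class of strategy spaces that guarantees pure equilibria for all weights and nondecreasing costs.

\begin{theorem}[Matroid Games]\label{matroid}
Theorems~\ref{reduction}, \ref{time} and~\ref{cls}, Corollary~\ref{exact}, and the first statement of Corollary~\ref{fptas} hold for matroid consumer games, with a modified Algorithm~\ref{alg} that computes at most $nm\lceil\log_2(K+1)\rceil$ fixed points.
\end{theorem}

The modified algorithm settles a consumer's purchases one at a time; see Appendix~\ref{multiple-proofs}.

\section{Discussion}\label{discussion}

Indivisibility destroys the uniqueness and the monotonicity of equilibrium loads, and it can make best responses slow. Our results show that near-equilibrium is nevertheless easy to reach, by a process in which each producer announces a single rising number. Unlike the myopic dynamics of~\cite{GT14}, this process needs a common budget, and its intermediate moves need not be improving.

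Some limits should be noted. Stability against coalitions cannot be added: already on identical producers, a version with coalitions of eight consumers is $\PLS$-complete~\cite{DM08}. Also, our results concern the second stage of the market. With weighted indivisible clients, a location game played before this stage may have no pure equilibrium at all~\cite{KLSUV24}.

The main remaining question is whether exact equilibria can be found in polynomial time when both the weights and the number of producers are unrestricted. For linear costs, a negative answer would imply that mean-payoff games are not solvable in polynomial time. We do not know a reduction in the opposite direction.

\appendix

\section{Proofs and Auxiliary Results}

\subsection{Proofs and Auxiliary Results for Section~\ref{main}}\label{main-proofs}

We first list the only properties of demand that the proof of Theorem~\ref{fixed} uses.

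\begin{lemma}[Substitutes]\label{substitutes}
For every producer $j$:
\begin{enumerate}
\item $D_j(\tau)$ weakly shrinks as $\tau_j$ rises, and weakly grows as any other level rises.
\item Whether $i\in D_j(\tau)$ depends on $\tau$ only through the quotes to $i$.
\item If $i\in D_j(\tau)$, then $q_{ij}(\tau)\le\beta$. Moreover, $v_j(\tau)\le W$.
\end{enumerate}
\end{lemma}

\begin{proof}
An unsettled consumer $i$ with $j\in S_i$ belongs to $D_j(\tau)$ iff $q_{ij}(\tau)\le\beta$ and the pair $(q_{ij}(\tau),j)$ lexicographically precedes $(q_{ik}(\tau),k)$ for all $k\in S_i-j$. Each $q_{ik}$ is a nondecreasing function of $\tau_k$ alone. Finally, $v_j$ counts each consumer at most once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
If $\tau_j=W$ and $i\in D_j(\tau)$, then $f_j(v_j(\tau))\le f_j(W+w_{ij})=q_{ij}(\tau)\le\beta$. So $j$ never overflows at level $W$, and $T$ is well defined. By Lemma~\ref{substitutes}(1), an overflow at $j$ persists when $\tau_j$ falls or when other levels rise. Hence $T$ is monotone, and $T_j(\tau)$ can be computed by binary search over $\Lambda$.

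Let $\sigma$ be backed and let $\tau=T(\tau)$. By the definition of $T$, we have $\tau\ge\sigma$ and no producer overflows at $\tau$. Fix $j$. We show that $v_j(\tau)\ge\tau_j$.

If $\tau_j=\sigma_j$, then $D_j(\tau)\supseteq D_j(\sigma)$ by Lemma~\ref{substitutes}(1). So $v_j(\tau)\ge v_j(\sigma)\ge\sigma_j=\tau_j$.

If $\tau_j>\sigma_j$, then $j$ overflows at $\tau'\eqdef(\tau_{-j},\tau_j-\frac1n)$. Let $i$ be the unique consumer for whom $x\eqdef\tau_j+\frac in$ is an integer. Every other consumer has the same quotes at $\tau$ and at $\tau'$. Since $j$ overflows at $\tau'$ but not at $\tau$, Lemma~\ref{substitutes} gives $i\notin D_j(\tau)$ and $D_j(\tau')=D_j(\tau)+i$. Therefore
\[
f_j(x-1+w_{ij})=q_{ij}(\tau')\le\beta<f_j\bigl(v_j(\tau')\bigr)=f_j\bigl(v_j(\tau)+w_{ij}\bigr).
\]
As $f_j$ is nondecreasing, $v_j(\tau)>x-1$. Both sides are integers, so $v_j(\tau)\ge x\ge\tau_j$.
\end{proof}

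The fixed point requested in line~\ref{call} exists by Tarski's theorem. During a run, $\tau$ never falls and $\lambda$ never rises. For a settled consumer $i$, let $\lambda_i$ be the value of $\lambda$ when she was settled. From that moment on,
\begin{equation}\label{deadline}
\lambda\le\lambda_i\le q_i(\tau).
\end{equation}

\begin{lemma}[Invariants]\label{invariants}
After every execution of line~\ref{settle}:
\begin{enumerate}
\item $c_i(s)\le\lambda$ for every $i\notin Z$, and $c_i(s)\le\lambda_i$ for every $i\in Z$.
\item For every producer $j$,
\[
\sum_{i\in Z:\,s_i=j}w_{ij}+\sum_{i\notin Z:\,d_i(\tau)=j}w_{ij}\ \ge\ \tau_j.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts hold initially, since $\lambda=K(s)$ and $\tau=0$. Settling a consumer preserves Part~1, by the definition of $\lambda_i$.

Assume that both parts hold, and consider the next round. Since $\beta\ge\alpha$, every unsettled consumer belongs to the demand for her favourite. Part~2 thus says that the base in line~\ref{call} is backed. By Theorem~\ref{fixed}, the new $\tau$ is backed and has no overflow. Let $D_j$ and $v_j$ be the demand and volume at this $\tau$, before $Z$ is next enlarged.

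Suppose that the round fails. Then $s$ and $\lambda$ are unchanged, so Part~1 holds. Each member of $D_j$ has best quote at most $\beta<\lambda$, so line~\ref{settle} leaves her unsettled, with favourite $j$. Every consumer counted in $v_j$ is therefore counted in the sum in Part~2. That sum is at least $v_j\ge\tau_j$.

Suppose that the round succeeds. Then every unsettled consumer moves to her favourite, and the new load on $j$ is $v_j$. Whichever consumers are settled next, the sum in Part~2 equals this load, and so is at least $\tau_j$. For Part~1, fix $j$. If $D_j\ne\emptyset$, then since $j$ does not overflow, all consumers at $j$ pay at most $\beta$. This is the new ceiling, and it is below every existing $\lambda_i$. If $D_j=\emptyset$, then $j$ serves only settled consumers. They were all at $j$ before, so their cost has not increased.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{reduction}]
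At each execution of line~\ref{call}, the gap $\lambda-\alpha$ is an integer between $1$ and $K$. Consider two consecutive executions with the same $Z$. If the first round succeeds, then $\lambda$ becomes $\beta$ and $\alpha$ does not decrease. If it fails, then $\lambda$ is unchanged and $\alpha$ becomes at least $\beta+1$. Either way, the gap is at least halved. There are therefore at most $\lceil\log_2(K+1)\rceil$ executions for each of the at most $n$ values of $Z\ne\cons$.

On termination $Z=\cons$, and Lemma~\ref{invariants}(2) gives $\ell^s_j\ge\tau_j$ for all $j$. Since $\ell^s_j$ is an integer and $\frac in<1$, also $\ell^s_j\ge\lfloor\tau_j+\frac in\rfloor$ for all $i$. By Lemma~\ref{invariants}(1) and~\eqref{deadline}, for every $i$ and every $j\in S_i-s_i$,
\[
c_i(s)\le\lambda_i\le q_{ij}(\tau)\le f_j(\ell^s_j+w_{ij}).
\]
So $s$ is a Nash equilibrium. Its peak cost is at most $\max_i\lambda_i\le K$.
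\end{proof}

\begin{proof}[Proof of Theorem~\ref{time}]
Implement line~\ref{call} as follows. Start at the base. While some $j$ has $T_j(\tau)>\tau_j$, replace $\tau_j$ by $T_j(\tau)$. The inequality $\tau\le T(\tau)$ holds at the base, and is preserved because $T$ is monotone. So this process stops at a fixed point.

Each replacement removes an overflow at $j$. It therefore changes $D_j$, and by Lemma~\ref{substitutes}(2) it strictly raises some quote. There are at most $nm$ quotes, each takes at most $V$ values, and none ever falls. Thus the entire run contains at most $nmV$ replacements. Each is found in polynomial time, and Theorem~\ref{reduction} bounds the number of rounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exact}]
In the first two cases $V$ is polynomially bounded, since $V\le2W+1$ and $V$ is at most the number of table entries or steps.

In the third case, the set $L_j$ of subset sums of the weights at $j$ has polynomial size and can be listed in polynomial time. Replace $f_j(x)$ by $f_j(\max\{y\in L_j\mid y\le x\})$. This changes no cost in any profile, and gives $V\le\max_j|L_j|$.

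For the fourth case we use the following result of Dang, Qi and Ye~\cite{DQY11} (see also~\cite{EPRY20}): for fixed $m$, a fixed point of a monotone self-map of $\{1,\ldots,N\}^m$ can be found by nested binary search with $O(\log^mN)$ evaluations. Apply it in line~\ref{call}, with $N=nW+1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{fptas}]
Let $K\eqdef K(s)$. If $K=0$, then $s$ is already an equilibrium. Otherwise, consider the thresholds $K(1+\varepsilon)^{-r}$ for $r=0,1,\ldots$, up to and including the first one below $1$. There are $O(\varepsilon^{-1}\log(K+1))$ of them. Let $\rho(c)$ be the number of thresholds strictly below $c$. Apply Theorem~\ref{time} to $s$ and the cost functions $\rho\circ f_j$.

In the resulting profile, let $c$ be a consumer's true cost, and let $c'$ be her true cost after some deviation. Then $\rho(c)\le\rho(K)$ and $\rho(c)\le\rho(c')$. As $K$ is a threshold, the first inequality gives $c\le K$. If $c=0$, then $c\le(1+\varepsilon)c'$ trivially. Otherwise, let $t$ be the largest threshold strictly below $c$. Since $t<K$, the number $(1+\varepsilon)t$ is also a threshold, so $c\le(1+\varepsilon)t$. The second inequality gives $t<c'$. Hence $c\le(1+\varepsilon)c'$.

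For the last statement, start from the profile of Lenstra, Shmoys and Tardos~\cite{LST90}, which is computable in polynomial time and has makespan at most twice the optimum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cls}]
In the problem \textsc{Tarski}, one is given a Boolean circuit computing a self-map of $\{1,\ldots,N\}^m$, and must find a fixed point or a violation of monotonicity. We use three known facts: \textsc{Tarski} is in $\PPAD\cap\PLS$~\cite{EPRY20}; both classes are closed under polynomial-time Turing reductions~\cite{BJ12}; and $\PPAD\cap\PLS=\CLS$~\cite{FGHS21}.

By Theorem~\ref{fixed}, the level map is monotone and a circuit for it can be built in polynomial time. So line~\ref{call} is one call to \textsc{Tarski}, and Theorem~\ref{reduction} is a polynomial-time Turing reduction.
\end{proof}

\subsection{Proofs and Auxiliary Results for Section~\ref{linear}}\label{linear-proofs}

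Beimel and Weinreb~\cite{BW06} showed that weighted threshold functions have monotone circuits of polynomial size. We include a short construction, in the form that we need.

\begin{lemma}[Weighted Quantiles]\label{quantile}
Given positive integers $p_1,\ldots,p_r$ and $\Theta\le\sum_ip_i$ in binary, one can build in polynomial time a circuit of binary $\min$ and $\max$ gates that computes
\[
Q(y_1,\ldots,y_r)\eqdef\max\Bigl\{\min_{i\in X}y_i\ \Big|\ X\subseteq\{1,\ldots,r\},\ \sum_{i\in X}p_i\ge\Theta\Bigr\}.
\]
\end{lemma}

\begin{proof}
We first build an AND/OR circuit that tests $\sum_{i=1}^rp_iz_i\ge\Theta$ for $z\in\{0,1\}^r$. Let $B$ be least with $2^B>\sum_ip_i$, and set $p_0\eqdef2^B-\Theta$ and $z_0\eqdef1$. Write $p_{i,t}$ for the bit of $p_i$ of value $2^t$. The carries in the binary addition $\sum_{i=0}^rp_iz_i$ are
\[
\gamma_0=0,\qquad\gamma_{t+1}=\Bigl\lfloor\tfrac12\Bigl(\gamma_t+\sum_{i=0}^rp_{i,t}z_i\Bigr)\Bigr\rfloor.
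\]
They satisfy $\gamma_t\le r$, and the test is equivalent to $\gamma_B\ge1$.

Represent $\gamma_t$ by the $r$ bits $\ind{\gamma_t\ge1},\ldots,\ind{\gamma_t\ge r}$. Sort these bits, together with the $r+1$ bits $p_{i,t}z_i$, into nonincreasing order, using a sorting network of AND and OR gates. The outputs in positions $2,4,\ldots,2r$ represent $\gamma_{t+1}$. Chaining $B$ such networks gives the circuit. The tested function is not constant, so all constant inputs can be eliminated.

Now replace AND by $\min$ and OR by $\max$. For every real $u$, the map $y\mapsto\ind{y\ge u}$ commutes with both operations. So the output is at least $u$ iff the set $\{i\mid y_i\ge u\}$ has weight at least $\Theta$, that is, iff $Q(y)\ge u$.
\end{proof}

A \emph{max-atom system} is a finite set of inequalities of the form $x\le\max\{y,y'\}+c$, where $x,y,y'$ are integer variables, not necessarily distinct, and $c$ is an integer given in binary. We use the known fact that satisfiability of max-atom systems is polynomial-time equivalent to solving mean-payoff games~\cite{MSS04,BNR08,AM10}.

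\begin{proof}[Proof of Theorem~\ref{mpg}]
After replacing $w_{ij}$ by $a_jw_{ij}$, we may assume that $f_j(x)=x+b_j$. By Theorem~\ref{reduction}, it suffices to find a fixed point of the level map for given $s$, $Z$, $\beta$ and base $\sigma$.

\emph{A formula for the level map.} Let $E_j\eqdef\{i\notin Z\mid j\in S_i\}$ and $e_{ij}\eqdef w_{ij}+b_j$. For $x\in\mathbb{Z}^{\cons\times\prods}$ and $i\in E_j$, define
\[
y_{ij}(x)\eqdef\min\Bigl(\{\beta-e_{ij}\}\cup\bigl\{x_{ik}+e_{ik}-e_{ij}-\ind{k<j}\ \big|\ k\in S_i-j\bigr\}\Bigr).
\]
For a vector $\tau$ of nonnegative multiples of $\frac1n$, let $\pi(\tau)_{ij}\eqdef\lfloor\tau_j+\frac in\rfloor$. Quotes, demand and $T$ are defined for such $\tau$ even if some of its coordinates exceed $W$, and still $T(\tau)\in\Lambda^\prods$. Writing $x=\pi(\tau)$, for $i\in E_j$ we have
\[
i\in D_j(\tau_{-j},t)\iff\bigl\lfloor t+\tfrac in\bigr\rfloor\le y_{ij}(x)\iff t<y_{ij}(x)+1-\tfrac in.
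\]
Producer $j$ overflows iff the total weight of its demand is at least
\[
\Theta_j\eqdef\max\Bigl\{1,\ \beta+1-b_j-\sum_{i\in Z:\,s_i=j}w_{ij}\Bigr\}.
\]
Let $Q_j$ be the function of Lemma~\ref{quantile} for the weights $(w_{ij})_{i\in E_j}$ and the threshold $\Theta_j$. If these weights sum to less than $\Theta_j$, then $j$ never overflows, and terms involving $Q_j$ are omitted below. It follows that $T(\tau)=R(\pi(\tau))$, where
\[
R_j(x)\eqdef\max\Bigl\{\sigma_j,\ Q_j\bigl((y_{ij}(x)+1-\tfrac in)_{i\in E_j}\bigr)\Bigr\}.
\]

\emph{Removing the rounding.} Let $\Phi\eqdef\pi\circ R$. If $x$ is a fixed point of $\Phi$, then $R(x)$ is a fixed point of $T=R\circ\pi$. Rounding down commutes with $\min$ and $\max$, and $\lfloor y+1+\frac{h-i}{n}\rfloor=y+\ind{i\le h}$ for integer $y$ and $h,i\in\cons$. Therefore
\[
\Phi(x)_{hj}=\max\Bigl\{\pi(\sigma)_{hj},\ Q_j\bigl((y_{ij}(x)+\ind{i\le h})_{i\in E_j}\bigr)\Bigr\}.
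\]
By Lemma~\ref{quantile}, we can build in polynomial time a circuit for $\Phi$ that uses only integer constants, additions of integer constants, $\min$ and $\max$. In particular $\Phi$ is monotone. Its coordinates lie between $0$ and $W+\beta$.

\emph{Finding a fixed point.} The set $X\eqdef\{x\in\mathbb{Z}^{\cons\times\prods}\mid x\le\Phi(x)\}$ contains $0$, is bounded above, and is closed under coordinatewise maximum. So it has a greatest element $x^*$. By monotonicity $\Phi(x^*)\in X$, and hence $\Phi(x^*)=x^*$.

We can test whether $x^*_{hj}\ge u$ with a max-atom system. Take a variable for each input and each gate of the circuit, and one more variable $z$. Impose:
\begin{itemize}
\item $g\le\max\{g',g''\}$ for a gate $g=\max\{g',g''\}$;
\item $g\le g'$ and $g\le g''$ for a gate $g=\min\{g',g''\}$;
\item $g\le g'+c$ for a gate $g=g'+c$, and $g\le z+c$ for a constant gate $g=c$;
\item that each input is at most the corresponding output;
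\item $z\le x_{hj}-u$.
\end{itemize}
Adding a constant to all variables preserves solutions, so we may take $z=0$. In a solution, each gate variable is then at most the true value of that gate on input $x$. Thus $x\in X$ and $x_{hj}\ge u$. Conversely, any such $x$ gives a solution, using the true gate values. So the system is satisfiable iff $x^*_{hj}\ge u$. Binary search on $u$ finds each coordinate of $x^*$ with polynomially many oracle calls.
\end{proof}

\subsection{Proof of Theorem~\ref{matroid}}\label{multiple-proofs}

Spans are taken in the matroid of the consumer under discussion. We use the exchange property of span: if $k\in\spn(X+j)\setminus\spn(X)$, then $j\in\spn(X+k)$.

\paragraph{Demand.}
Each consumer $i$ now has a set $Z_i\subseteq s_i$ of settled purchases. Order $S_i\setminus Z_i$ lexicographically by $(q_{ij}(\tau),j)$, and denote this order by $\prec_i$. Her greedy choice under budget $\beta$ is
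\[
G_i^\beta\eqdef\bigl\{j\in S_i\setminus Z_i\ \big|\ q_{ij}(\tau)\le\beta,\ j\notin\spn(Z_i\cup\{k\mid k\prec_ij\})\bigr\}.
\]
The set $Z_i\cup G_i^\beta$ is independent, grows with $\beta$, and spans every producer whose quote to $i$ is at most $\beta$. Let $D_j(\tau)\eqdef\{i\mid j\in G_i^\beta\}$ and $v_j(\tau)\eqdef\sum_{i:\,j\in Z_i\cup G_i^\beta}w_{ij}$. Define overflow, backing and $T$ as before.

The set of predecessors of $j$ grows with $\tau_j$ and shrinks as other levels rise. So Lemma~\ref{substitutes} holds, and with it Theorem~\ref{fixed}.

\paragraph{The algorithm.}
Let $A_i\eqdef\{k\in S_i\setminus Z_i\mid q_{ik}(\tau)<\lambda\}$, always evaluated at the current values. Make the following changes to Algorithm~\ref{alg}.
\begin{itemize}
\item In line~\ref{settle}, while some $j\in s_i$ lies outside $\spn(Z_i\cup A_i)$, add it to $Z_i$ and record $\lambda_{ij}\eqdef\lambda$. Afterwards $Z_i\cup A_i$ spans the matroid, so $Z_i\cup G_i^{\lambda-1}$ is a basis.
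\item Return $s$ once $Z_i=s_i$ for all $i$.
\item Let $\alpha$ be the least nonnegative budget for which every $Z_i\cup G_i^\alpha$ is a basis. Then $\alpha<\lambda$.
\item A round succeeds if, at the new levels, every $Z_i\cup G_i^\beta$ is a basis. In that case set $s_i\gets Z_i\cup G_i^\beta$ and $\lambda\gets\beta$.
\end{itemize}
As before, the gap $\lambda-\alpha$ is at least halved between consecutive rounds with the same settled sets. At most $nm$ purchases are settled, which gives the stated number of rounds.

\paragraph{Backing.}
We claim that after each settling step,
\begin{equation}\label{matroid-backing}
\sum_{i:\,j\in Z_i\cup G_i^{\lambda-1}}w_{ij}\ge\tau_j\qquad\text{for every }j.
\end{equation}
This holds initially. Assuming it, the base of the next round is backed, because $G_i^\beta=G_i^{\lambda-1}$ there. So the new levels are backed by Theorem~\ref{fixed}.

Settling an element outside $\spn(Z_i\cup A_i)$ does not change $A_i$. By the exchange property, it does not change $G_i^{\lambda-1}$ either. After a failed round, $G_i^\beta\subseteq G_i^{\lambda-1}$ and $Z_i$ only grows, so~\eqref{matroid-backing} follows. After a successful round, $G_i^{\lambda-1}\subseteq s_i$ for the new $\lambda$ and $s$. Once the settling step ends, $Z_i\cup G_i^{\lambda-1}$ is a basis inside $s_i$, and so equals $s_i$. The left side of~\eqref{matroid-backing} is then the volume at the fixed point, which is at least $\tau_j$.

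\paragraph{Costs.}
Each unsettled purchase $j\in s_i\setminus Z_i$ has $f_j(\ell^s_j)\le\lambda$, and each settled one has $f_j(\ell^s_j)\le\lambda_{ij}$. Indeed, after a successful round a producer with nonempty demand costs at most the new ceiling, and the load on any other producer has not increased.

\paragraph{Exchanges.}
For each $j\in Z_i$ we maintain the following.
\begin{enumerate}
\item[(a)] While $\lambda=\lambda_{ij}$, we have $j\notin\spn((Z_i-j)\cup A_i)$.
\item[(b)] Once $\lambda<\lambda_{ij}$, every $k\in S_i\setminus Z_i$ with $q_{ik}(\tau)<\lambda_{ij}$ lies in $\spn(s_i-j)$.
\end{enumerate}
Statement (a) holds when $j$ is settled. Rising levels preserve both statements. Settling another element $j'$ clearly preserves (b). If it broke (a), the exchange property would give $j'\in\spn(Z_i\cup A_i)$, contrary to the settling rule.

It remains to consider a successful round, which replaces $s_i$ by a basis $s'_i$ with $Z_i\subseteq s'_i\subseteq Z_i\cup A_i$. Here $A_i$ is evaluated at the new levels and the old ceiling. Suppose that (a) applies. Then $\spn((Z_i-j)\cup A_i)$ contains $s'_i-j$ and does not have full rank, so it equals $\spn(s'_i-j)$. This gives (b) for $s'_i$. Suppose instead that (b) applies. Then $s'_i-j\subseteq\spn(s_i-j)$. Both $s'_i-j$ and $s_i-j$ are independent and have the same size, so their spans agree and (b) persists.

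\paragraph{Conclusion.}
On termination $Z_i=s_i$, so $\ell^s_j\ge\tau_j$ for all $j$ by~\eqref{matroid-backing}. Let $j\in s_i$ and $k\in S_i\setminus s_i$ be such that $s_i-j+k$ is a basis. Each of (a) and (b) implies $q_{ik}(\tau)\ge\lambda_{ij}$. Hence
\begin{equation}\label{swap}
f_j(\ell^s_j)\le\lambda_{ij}\le q_{ik}(\tau)\le f_k(\ell^s_k+w_{ik}).
\end{equation}
By Brualdi's theorem~\cite{Brualdi69}, for any other basis $s'_i$ there is a bijection $\varphi:s_i\setminus s'_i\to s'_i\setminus s_i$ such that every $s_i-j+\varphi(j)$ is a basis. Summing~\eqref{swap} along $\varphi$ shows that $i$ does not gain by deviating to $s'_i$. So $s$ is a Nash equilibrium, and its peak cost is at most $K$.

This proves the analogue of Theorem~\ref{reduction}. The proofs of Theorems~\ref{time} and~\ref{cls} and of Corollary~\ref{exact} now apply unchanged. For the approximation scheme, run the algorithm with the costs $\rho\circ f_j$. The argument in the proof of Corollary~\ref{fptas} turns~\eqref{swap} into $f_j(\ell^s_j)\le(1+\varepsilon)f_k(\ell^s_k+w_{ik})$ for the true costs, and we again sum along $\varphi$.\qed

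\end{document}
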